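\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\pv}{pv}
\DeclareMathOperator{\RE}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddt}{\frac{d}{dt}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Generic breakdown for the Muskat problem with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-phase Muskat problem in the stable regime, for initial graphs $\la g$ of large amplitude $\la$. In every dimension, and for an open and dense set of profiles $g$, we prove that no solution can remain a graph for all time. For two-dimensional flows the criterion is explicit and holds for all positive viscosities: it suffices that $g\in H^{3/2}(\R)$ have two humps separated by a valley lying above the level at infinity. For equal viscosities and Morse profiles with an intermediate critical value, the lifespan is at most $C\la^{-1/2}$. These results apply to weak solutions. They rest on an incompatibility between the motions of the two fluids near a steep interface.
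\end{abstract}

\maketitle

\section{Introduction}

The Muskat problem describes the interface between two fluids in a porous medium. When the interface is a graph and the heavier fluid lies below, the problem is parabolic, and its local theory has reached the critical level. Alazard and Nguyen~\cite{AN} proved that the two-dimensional Muskat equation is locally well-posed for every datum in $H^{3/2}(\R)$, and globally well-posed when the $\dot H^{3/2}$-norm is small. On the other hand, Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez~\cite{CCFGL} constructed graphs which turn over in finite time.

This leaves a basic question about large data: is breakdown exceptional, or is it the rule? Given a profile $g$, the solution with datum $\la g$ is global for small $\la$, and one wants to know what happens for large $\la$. We prove that \textbf{breakdown is the rule}. For two-dimensional flows it can be predicted from the shape of $g$.

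\subsection{Main results}

We write $z=(x,y)\in\R^d\times\R$ and denote by $e$ the upward unit vector. The heavy fluid occupies $\{y<f(t,x)\}$ and has viscosity $\nu_->0$. The light fluid occupies $\{y>f(t,x)\}$ and has viscosity $\nu_+>0$. The density jump is equal to $2$. Let $\nu$ be the resulting piecewise constant viscosity, and set
$$
\sigma=\un_{\{y<f\}}-\un_{\{y<0\}}.
$$
After subtracting the hydrostatic pressure of the flat state, Darcy's law reads
\begin{equation}\label{darcy}
\dive u=0,\qquad \nu u+2\sigma e=-\nabla p .
\end{equation}
The interface moves with $u$. For $d=1$ and $\nu_\pm=1$ this gives the Muskat equation~\cite{CG}
\begin{equation}\label{muskat}
\partial_tf=\frac1\pi\pv\int_\R\frac{\partial_x\Delta_\alpha f}{1+(\Delta_\alpha f)^2}\,d\alpha,
\qquad \Delta_\alpha f(x)=\frac{f(x)-f(x-\alpha)}{\alpha}.
\end{equation}

Since our results assert that solutions do not exist, we work in a large class. Let $C_0(\R^d)$ be the space of continuous functions vanishing at infinity, and let $E=C_0(\R^d)\cap L^2(\R^d)$.

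\begin{definition}\label{D:graph}
A graph solution on $[0,T]$ with datum $f_0\in E$ consists of $f\in C^0([0,T];C_0(\R^d))$, with $f(0)=f_0$, and $u\in L^2((0,T)\times\R^{d+1})$, such that:
\begin{enumerate}[(a)]
\item for almost every $t$, \eqref{darcy} holds in the sense of distributions for some $p$;
\item for all $\varphi\in C^1_c([0,T]\times\R^{d+1})$, the function $t\mapsto\iint_{y<f}\varphi\,dz$ is absolutely continuous and
\begin{equation}\label{transport}
\ddt\iint_{y<f}\varphi\,dz=\iint_{y<f}(\partial_t\varphi+u\cdot\nabla\varphi)\,dz;
\end{equation}
\item for all $t\in[0,T]$,
\begin{equation}\label{energy}
\|f(t)\|_{L^2}^2+\int_0^t\!\!\iint\nu|u|^2\,dz\,dt'\le\|f_0\|_{L^2}^2 .
\end{equation}
\end{enumerate}
We denote by $T(f_0)\in[0,+\infty]$ the supremum of the times $T$ for which such a solution exists.
\end{definition}

These conditions are the weak form of the physical problem, together with its energy balance. No derivative of $f$ is assumed to exist, and no uniqueness is needed. We check in Proposition~\ref{P:endpoint} that the solutions of~\cite{AN} are graph solutions.

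\begin{theorem}\label{T:generic}
Let $d\ge1$ and $s>d/2$. If $d=1$, let $\nu_\pm>0$ be arbitrary; if $d\ge2$, let $\nu_\pm=1$. There is an open and dense set $\mathcal O\subset H^s(\R^d)$ such that, for every $g\in\mathcal O$,
$$
T(\la g)\le\la\quad\text{for all sufficiently large }\la .
$$
\end{theorem}

When $d=1$ we can say which profiles break. We say that $g$ \emph{has a valley} if there are $x_1<x_2$ such that
\begin{equation}\label{valley}
0<\min_{[x_1,x_2]}g<\min\{g(x_1),g(x_2)\}.
\end{equation}

\begin{theorem}\label{T:2d}
Let $d=1$.

$i)$ Let $\nu_\pm>0$ and $g\in H^{3/2}(\R)$. If $g$ or $-g$ has a valley, then
$$
\lim_{\la\to+\infty}\la^{-1}\,T(\la g)=0 .
$$

$ii)$ Let $\nu_\pm=1$ and $g\in E\cap C^2(\R)$. Assume that $g$ has a critical value $m\notin\{0,\inf g,\sup g\}$ and that the critical points in $\{g=m\}$ are non-degenerate. Then
$$
\limsup_{\la\to+\infty}\la^{1/2}\,T(\la g)<+\infty .
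$$
\end{theorem}

An explicit bound for the last limit is given in Proposition~\ref{P:morse}. For example, both statements apply to $e^{-(x-1)^2}+e^{-(x+1)^2}$, and statement $ii)$ applies to every wave packet $e^{-x^2}\cos(kx)$ with $k\neq0$.

Combining this with~\cite{AN}, we obtain the behavior at both ends of a generic ray in the critical space.

\begin{corollary}\label{C:endpoint}
The set of $g\in H^{3/2}(\R)$ which have a valley is open and dense. For each such $g$, the solution of \eqref{muskat} with datum $\la g$ is global when $\la>0$ is small, and has a finite lifespan when $\la$ is large.
\end{corollary}

\begin{remark}
Three things are not proved here. First, we show that the interface cannot persist as a graph, but we do not show that it turns over smoothly; another singularity might come first. In particular we do not decide whether a bounded slope suffices for regularity, a question raised in~\cite{CGSV}. Second, we prove no matching lower bound for the lifespan. Third, we leave open the fate of the simplest profiles, such as a single hump.
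\end{remark}

\subsection{Comparison with previous works}

Global regularity is known under various size conditions: see~\cite{CCGS,CGSV,CL,AN} for equal viscosities and~\cite{GGPS} for a viscosity jump. Cameron~\cite{Cameron} allows any datum for which the product of the largest upward and downward slopes is less than $1$, and Deng, Lei and Lin~\cite{DLL} obtained global weak solutions for large monotone data. Local well-posedness is known in several other critical spaces, see~\cite{CNX,Besov}. For the one-phase problem, which corresponds to $\nu_+=0$, graphs of any size evolve globally as graphs~\cite{DGN,AK}. Theorem~\ref{T:2d} shows that this fails as soon as the upper fluid has a positive viscosity, however small.

The closest earlier work is~\cite{CCFGL}. There one starts from an analytic curve with a vertical tangent, at which the horizontal velocity has a shear of the right sign, and solves the equation for a short time in both directions. Loss of smoothness after turning is proved in~\cite{CCFG}, and a return to the stable regime in~\cite{CGZ}. These constructions produce special data, close to a curve which is about to turn. They do not decide the fate of a prescribed profile. The idea that a shear overturns a nearly vertical wall, which we use in Section~\ref{S:morse}, comes from~\cite{CCFGL}.

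In the half-plane, Zlato\v{s}~\cite{Zlatos} obtained singularities from small data, for interfaces touching the bottom. Our setting has no boundary. Blow-up for smooth densities, which is a different problem, is the subject of the recent papers~\cite{Dai,Zheng}.

Two other ideas should be credited. The approximation of Darcy's law in tall and narrow geometries is known as \emph{vertical equilibrium}, see Yortsos~\cite{Yortsos}; a related picture appears in Otto's work~\cite{Otto} on the unstable problem. Kiselev and Yao~\cite{KY} combined the potential energy balance with the conservation of areas to prove small scale formation for smooth densities.

\subsection{Strategy of the proof}

We never estimate a derivative of $f$. We assume that a graph solution exists for too long, and we contradict the positivity of the measure $dx$ carried by the graph.

\subsubsection*{The two fluids move at different speeds}
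At heights of order $\la$, the heavy fluid forms columns whose total width is of order $1$. In this geometry the vertical pressure gradient is negligible. By \eqref{darcy}, the heavy fluid falls with speed
$$
c=2/\nu_-,
$$
while the light fluid does not move vertically. So the distribution of the values of $f$ over the whole line is translated downward with speed $c$. However, the light fluid in a valley is trapped between two heavy walls, so the distribution of the values of $f$ over the valley does not move.

The second distribution is a part of the first. At time $\tau\la$, for $\tau$ small, this gives
\begin{equation}\label{key}
\int_{x_1}^{x_2}\phi(g(x))\,dx\le\int_\R\phi(g(x)-c\tau)\,dx
\end{equation}
for test functions $\phi\ge0$ supported below the tops of the walls. If the bottom of the valley is flat, then the distribution on the left has infinite density there. This is impossible for a whole interval of values of $\tau$.

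The argument is stable under perturbations which are small only in $E$. We say that a valley \eqref{valley} is \emph{flat} if $g$ is differentiable at some point where the minimum is attained. For $d\ge2$, we say that $g$ \emph{has a crater} if there are $m>0$ and a bounded open set $D$ such that
\begin{equation}\label{crater}
g>m\ \text{ on }\partial D,\qquad |D\cap\{g=m\}|>0 .
\end{equation}

\begin{theorem}\label{T:robust}
Let $g\in E$. Assume either that $d=1$ and $g$ has a flat valley, or that $d\ge2$, $\nu_\pm=1$ and $g$ has a crater. If $\la_n\to+\infty$ and $g_n\to g$ in $E$, then $\la_n^{-1}T(\la_ng_n)\to0$.
\end{theorem}

Theorem~\ref{T:generic} and statement $i)$ of Theorem~\ref{T:2d} follow from this result. The critical space enters through an elementary fact: every valley of a function in $H^{3/2}(\R)$ is flat.

\subsubsection*{The time scale $\la^{-1/2}$}
In a box of unit size, the measure $dx$ on the graph of $\la g$ has mass of order $\la^{-1/2}$ near a non-degenerate extremum, but only of order $\la^{-1}$ near a regular point. The extremum therefore induces a shear of size $\la^{-1/2}$ on any wall at the same height, whereas that wall is inclined to the vertical by an angle of order $\la^{-1}$. We show by compactness that this shear persists long enough to overturn the wall.

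\subsection{Plan of the paper}
Section~\ref{S:prelim} contains identities for graph solutions and a description of the velocity. In Section~\ref{S:VE} we justify vertical equilibrium. In Section~\ref{S:trap} we study the trapped light fluid and prove Theorem~\ref{T:robust}. Section~\ref{S:morse} treats Morse profiles. The main theorems are deduced in Section~\ref{S:end}.

\subsection{Notations}
We write $u=(u^h,u^v)$ for the horizontal and vertical components of a vector, and $\jb{y}=\sqrt{1+y^2}$. The norm of $u(t)$ in $L^2(\R^{d+1})$ is denoted by $\|u(t)\|$. For $U\subset[0,T]\times\R^d$ we set $U(t)=\{x:(t,x)\in U\}$. Constants $C$ never depend on $\la$ or $t$. Identities involving $d/dt$ hold for almost every $t$, the differentiated function being absolutely continuous.

\section{Preliminaries about the Muskat problem}\label{S:prelim}

\subsection{Solutions in the endpoint space}

\begin{proposition}\label{P:endpoint}
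Let $d=1$ and $\nu_\pm=1$. If $f\in C^0([0,T];H^{3/2}(\R))$ solves \eqref{muskat}, then there is $u$ such that $(f,u)$ is a graph solution.
\end{proposition}

\begin{proof}
Let $\mathcal M(f)$ be the right-hand side of \eqref{muskat}. By~\cite[Proposition~2.3]{AL}, $\mathcal M$ is a locally Lipschitz map from $H^{3/2}(\R)$ to $L^2(\R)$.

For $f\in C_c^\infty(\R)$, let $u_f$ be the orthogonal projection of $-2\sigma e$ onto the divergence-free fields in $L^2(\R^2)$. The derivation of \eqref{muskat} in~\cite{CG} is the identity $\mathcal M(f)=u_f\cdot(-\partial_xf,1)$ on the graph. Green's formula then gives, for $\varphi\in C^1_c(\R^2)$,
\begin{gather}
\int\varphi(x,f(x))\,\mathcal M(f)\,dx=\iint_{y<f}u_f\cdot\nabla\varphi\,dz,\label{green1}\\
\|u_f\|^2=-2\iint\sigma\,u_f\cdot\nabla y\,dz=-2\int f\,\mathcal M(f)\,dx.\label{green2}
\end{gather}
Now approximate $f\in H^{3/2}$ by functions in $C_c^\infty$. By \eqref{green2} the velocities have a weak limit point $u_f$ in $L^2$. It solves \eqref{darcy}, it satisfies \eqref{green1}, and $\|u_f\|^2\le-2\int f\mathcal M(f)\,dx$. Two solutions of \eqref{darcy} in $L^2$ differ by a harmonic field in $L^2$, so they coincide. Hence $f\mapsto u_f$ is continuous from $H^{3/2}$ to $L^2$ with its weak topology.

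A solution in $C^0([0,T];H^{3/2})$ belongs to $C^1([0,T];L^2)$. The chain rule now gives \eqref{transport} and \eqref{energy} with $u(t)=u_{f(t)}$.
\end{proof}

\subsection{Components of level sets}

Since $\dive u=0$, identity \eqref{transport} also holds with $\{y>f\}$ in place of $\{y<f\}$. In the next lemma, level sets of $f$ and their connected components are taken in $[0,T]\times\R^d$.

\begin{lemma}\label{L:level}
Let $(f,u)$ be a graph solution and let $0<Y<Y'$.

$i)$ Let $U$ be a union of components of $\{f>Y\}$, and let $\Phi\in C^2([0,T]\times\R)$ vanish for $y\le Y'$. Then
$$
\ddt\int_{U(t)}\Phi(t,f)\,dx=\int_{U(t)}\partial_t\Phi(t,f)\,dx+\int_{U(t)}\int_{y<f}\partial_y^2\Phi\,u^v\,dy\,dx .
$$

$ii)$ Let $V$ be a bounded union of components of $\{f<Y'\}$, and let $\Phi\in C^2(\R)$ vanish for $y\ge Y$. Then
$$
\ddt\int_{V(t)}\Phi(f)\,dx=-\int_{V(t)}\int_{y>f}\Phi''\,u^v\,dy\,dx .
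$$

$iii)$ If $G(t)$ denotes either $\int_{U(t)}(f-Y')_+^3\,dx$ or $\int_{V(t)}(Y-f)_+^3\,dx$, then
\begin{equation}\label{cubic}
\big|G(t)^{1/2}-G(0)^{1/2}\big|\le\sqrt3\int_0^t\|u(t')\|\,dt' .
\end{equation}
\end{lemma}

\begin{proof}
$i)$ The set $U$ is both open and closed in $\{f>Y\}$. So, with $F=\{f\ge Y'\}$, the sets $F\cap U$ and $F\setminus U$ are compact and disjoint. Choose a smooth compactly supported function $\Theta(t,x)$ which equals $1$ near the first set and $0$ near the second. Apply \eqref{transport} with $\varphi=\Theta\,\partial_y\Phi$; a cutoff at large $|y|$ has no effect because $f$ is bounded. If $y<f(t,x)$ and $\partial_y\Phi(t,y)\neq0$, then $(t,x)\in F$. Thus the derivatives of $\Theta$ do not contribute, and the identity follows.

$ii)$ Argue in the same way with $F=\{f\le Y\}$. Now $F\cap V$ is compact and $F\setminus V$ is closed. Use \eqref{transport} on $\{y>f\}$ with $\varphi=-\Theta\,\Phi'$.

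$iii)$ Take $\Phi=(y-Y')_+^3$ in $i)$ or $\Phi=(Y-y)_+^3$ in $ii)$. The Cauchy--Schwarz inequality gives $|G'|\le6\|u\|(G/3)^{1/2}$, which implies \eqref{cubic}.
\end{proof}

\subsection{The velocity for equal viscosities}

Let $K(z)=-2|\mathbb S^d|^{-1}z/|z|^{d+1}$. This is a gradient field with $\dive K=-2\delta_0$.

\begin{lemma}\label{L:BS}
Let $\nu_\pm=1$, $A,\alpha>0$ and $\la\ge1$. Let $f\in E$ satisfy $\|f\|_{L^2}\le A\la$, and let $u\in L^2$ solve \eqref{darcy}. Define a positive measure $\mu$ by
$$
\int\varphi\,d\mu=\int_{\{f>\alpha\la\}}\varphi(x,f(x))\,dx .
$$
Then $\mu$ has mass at most $A^2/\alpha^2$. In the region $y\ge2\alpha\la$ we have
\begin{equation}\label{BS}
u=-2\,\un_{\{y<f\}}e+v,\qquad v=K*\mu+w,\qquad |w|+\la|\nabla w|\le C\la^{-d/2},
\end{equation}
where $C$ depends only on $A,\alpha,d$.
\end{lemma}

\begin{proof}
The mass bound is Chebyshev's inequality. Set $Z(x')=(x',f(x'))$, $Z_0(x')=(x',0)$ and
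$$
v(z)=\int_{\R^d}\big[K(z-Z(x'))-K(z-Z_0(x'))\big]\,dx' .
$$
Let $B_R$ be the ball of radius $R$ centered at $0$, with $R$ large. Since $f$ is bounded, the integrand has norm $O(\log R)$ in $L^1(B_R)$ when $|x'|\le2R$, and it is $O(|x'|^{-d-1})$ on $B_R$ when $|x'|>2R$. Hence $v\in L^1_{\rm loc}$, and the mean of $|v|$ over $B_R$ tends to $0$. The same is true of $|u|$ and $|\sigma|$.

The field $v$ is curl-free and $\dive v=2\partial_y\sigma$. Therefore $u+2\sigma e-v$ is harmonic, and it vanishes by the mean value property.

It remains to bound $w=v-K*\mu$ for $y\ge2\alpha\la$. The points with $f(x')\le\alpha\la$ contribute at most
$$
C\int\frac{|f(x')|}{(|x-x'|+\la)^{d+1}}\,dx'\le C\|f\|_{L^2}\,\la^{-1-d/2}\le C\la^{-d/2}.
$$
The other points contribute $\int_{\{f>\alpha\la\}}|K(z-Z_0(x'))|\,dx'\le C\la^{-d}$. Differentiating the kernels gains a factor $C/\la$.
\end{proof}

\section{Vertical equilibrium}\label{S:VE}

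In this section and the next one, we fix $\tau\in(0,1]$ and sequences $\la_n\to+\infty$ and $g_n\to g$ in $E$. We make the following assumption:
\begin{equation}\label{H}
\text{for each $n$ there is a graph solution on $[0,\tau\la_n]$ with datum $\la_ng_n$.}
\end{equation}
We drop the index $n$ and write $T=\tau\la$. By \eqref{energy},
\begin{equation}\label{basic}
\big|\{f(t)>\alpha\la\}\big|\le C\alpha^{-2},\qquad \int_0^T\|u(t)\|\,dt\le C\tau^{1/2}\la^{3/2},
\end{equation}
with $C$ independent of $\alpha>0$ and $\tau$. For $y>0$, Darcy's law gives
\begin{equation}\label{uv}
u^v=-c-\nu_-^{-1}\partial_yp\quad\text{in }\{y<f\},\qquad u^v=-\nu_+^{-1}\partial_yp\quad\text{in }\{y>f\}.
\end{equation}

The next lemma shows that $\partial_yp$ is negligible. It uses the fact that each vertical line meets each fluid in an interval.

\begin{lemma}\label{L:pressure}
Let $J\subset(0,+\infty)$ be a compact interval and let $A>0$. Let $\Psi(t,\cdot)$ be a $C^1$ function supported in $\la J$, with $|\Psi|+\la|\partial_y\Psi|\le A\la^{-2}$. Let $\Theta(t,x)$ be measurable, with $|\Theta|\le1$ and $|\{\Theta(t,\cdot)\ne0\}|\le A$. Then
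$$
\int_0^T\bigg|\int\Theta\int_{y<f}\Psi\,\partial_yp\,dy\,dx\bigg|\,dt\le C\la^{-1/4}.
$$
The same bound holds with $y>f$ in place of $y<f$.
\end{lemma}

\begin{proof}
Fix $t$ and let $N$ be the norm of $\nabla p$ in $L^2(\R^d\times\la J)$. By \eqref{darcy} and \eqref{basic}, we have $N\le C(\|u(t)\|+\la^{1/2})$.

Set $R=\la^{1/2}$. Let $\bar p(x,y)$ be the mean of $p(\cdot,y)$ over the cube $x+[0,R]^d$, and let $q=p-\bar p$. Since $|\partial_y\bar p(x,y)|\le R^{-d/2}\|\partial_yp(\cdot,y)\|_{L^2}$, the contribution of $\bar p$ is at most
$$
C\la^{-2}R^{-d/2}\la^{1/2}N\le C\la^{-7/4}N .
$$

In $L^2(\R^d\times\la J)$, the norm of $q$ is at most $CRN$ and that of $\partial_yq$ is at most $2N$. The one-dimensional Sobolev inequality in $y$ gives
$$
\int\sup_{y\in\la J}|q(x,y)|^2\,dx\le C\big(\la^{-1}R^2+R\big)N^2\le C\la^{1/2}N^2 .
$$
Integrating by parts on the half-line $y<f(x)$, or $y>f(x)$, we get
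$$
\Big|\int\Psi\,\partial_yq\,dy\Big|\le C\la^{-2}\sup_{y\in\la J}|q(x,y)| .
$$
By the Cauchy--Schwarz inequality in $x$, the contribution of $q$ is also at most $C\la^{-7/4}N$. Finally, $\int_0^TN\,dt\le C\la^{3/2}$ by \eqref{basic}.
\end{proof}

\begin{proposition}\label{P:fall}
Assume \eqref{H}. For every $\phi\in C_c^\infty((0,+\infty))$,
$$
\lim_{n\to\infty}\int\phi\big(f(T,x)/\la\big)\,dx=\int\phi(g(x)-c\tau)\,dx .
$$
\end{proposition}

\begin{proof}
Choose $\alpha>0$ with $\supp\phi\subset(2\alpha,+\infty)$. Apply Lemma~\ref{L:level}~$i)$ with $U=\{f>\alpha\la\}$ and
$$
\Phi(t,y)=\phi\Big(\frac{y-c(T-t)}{\la}\Big).
$$
We have $\partial_t\Phi=c\,\partial_y\Phi$ and $\int_{y<f}\partial_y^2\Phi\,dy=\partial_y\Phi(t,f)$. So the term $-c$ in \eqref{uv} cancels the term with $\partial_t\Phi$, and
$$
\ddt\int\Phi(t,f)\,dx=-\nu_-^{-1}\int_{U(t)}\int_{y<f}\partial_y^2\Phi\,\partial_yp\,dy\,dx .
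$$
By \eqref{basic} and Lemma~\ref{L:pressure}, the time integral of the right-hand side is $O(\la^{-1/4})$. At $t=0$ we have $\int\Phi(0,f)\,dx=\int\phi(g_n-c\tau)\,dx$, which converges to $\int\phi(g-c\tau)\,dx$ because $g_n\to g$ in $C_0$.
\end{proof}

\section{The trapped light fluid}\label{S:trap}

\subsection{Valleys}

\begin{proposition}\label{P:valley}
Let $d=1$, $Y>0$ and $x_1<x_2$, with $g(x_1)>Y$ and $g(x_2)>Y$. There is $\tau_0>0$ such that, if \eqref{H} holds with $\tau\le\tau_0$, then \eqref{key} holds for all non-negative $\phi\in C_c^\infty((0,Y))$.
\end{proposition}

\begin{proof}
\textit{Step 1: the two walls persist.}
Choose $Y'$ with $Y<Y'<g(x_i)$ for $i=1,2$. For large $n$, let $U_i$ be the component of $\{f>\la Y\}$ which contains $(0,x_i)$, and set
$$
G_i(t)=\int_{U_i(t)}(f-\la Y')_+^3\,dx .
$$
By uniform convergence, $G_i(0)\ge c_0\la^3$ for some $c_0>0$. By \eqref{cubic} and \eqref{basic},
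$$
G_i(T)^{1/2}\ge\big(c_0^{1/2}-C\tau^{1/2}\big)\la^{3/2}.
$$
We fix $\tau_0$ so that the right-hand side is positive for $\tau\le\tau_0$. Then $U_i(T)$ is not empty. As $U_i$ is connected and relatively open, it contains a path $\gamma_i$ from $(0,x_i)$ to the line $t=T$.

\textit{Step 2: the light fluid is trapped.}
Let $V$ be the union of the components of $\{f<\la Y\}$ which meet $\{0\}\times(x_1,x_2)$. Choose $R$ such that $\gamma_1$ and $\gamma_2$ lie in $\{|x|<R\}$. In the strip $[0,T]\times\R$, any path from $\{0\}\times(x_1,x_2)$ to $\{x=-R\}$ or to $\{0\}\times(-\infty,x_1]$ meets $\gamma_1$. The same holds on the right with $\gamma_2$. Since $f>\la Y$ on $\gamma_1\cup\gamma_2$, the set $V$ is bounded and
$$
V(0)=(x_1,x_2)\cap\{g_n<Y\}.
$$

Choose $Y_1<Y_2<Y$ with $\supp\phi\subset(0,Y_1)$. By \eqref{cubic} and \eqref{basic}, we have $\int_{V(t)}(\la Y_2-f)_+^3\,dx\le C\la^3$ on $[0,T]$. Hence the set $S(t)=V(t)\cap\{f(t)<\la Y_1\}$ has measure at most $C$.

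\textit{Step 3: conclusion.}
Let $\Phi(y)=\phi(y/\la)$. By Lemma~\ref{L:level}~$ii)$ and \eqref{uv},
$$
\ddt\int_{V(t)}\Phi(f)\,dx=\nu_+^{-1}\int_{S(t)}\int_{y>f}\Phi''\,\partial_yp\,dy\,dx .
$$
Using Lemma~\ref{L:pressure} and then $\phi\ge0$, we obtain
$$
\int_{x_1}^{x_2}\phi(g_n)\,dx=\int_{V(T)}\Phi(f(T))\,dx+O(\la^{-1/4})\le\int_\R\Phi(f(T))\,dx+O(\la^{-1/4}).
$$
Proposition~\ref{P:fall} now gives \eqref{key}.
\end{proof}

\subsection{Craters}

In higher dimension we cannot exclude that narrow breaches open in the rim. We estimate instead the amount of light fluid which can escape through them.

\begin{proposition}\label{P:crater}
Let $d\ge2$ and $\nu_\pm=1$, and assume \eqref{crater}. There are $\tau_0,C_1>0$ such that, if \eqref{H} holds with $\tau\le\tau_0$, then
$$
|D\cap\{g=m\}|\le\big|\{m<g<m+3\tau\}\big|+C_1\tau^{1/2}.
$$
\end{proposition}

\begin{proof}
By \eqref{crater} we can find $\eps>0$ and $\Theta,\Theta_1\in C_c^\infty(\R^d;[0,1])$ such that
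$$
\Theta=1\ \text{on }D,\qquad \Theta_1=1\ \text{on }\supp\nabla\Theta,\qquad g>m+3\eps\ \text{on }\supp\Theta_1 .
$$
Set $\tau_0=\min\{1,\eps,m/2\}$ and $J=[m/2,m+2\eps]$. The constants $C$ in this proof do not depend on $\tau$.

We have $\int_\R|K^h(x,y)|\,dy=C|x|^{1-d}$. Lemma~\ref{L:BS} with $\alpha=m/4$ therefore gives, for almost every $(t,x)$,
\begin{equation}\label{uh}
\int_{\la J}|u^h(t,x,y)|\,dy\le C\int_{\{f>\alpha\la\}}\frac{dx'}{|x-x'|^{d-1}}+C\la^{1-d/2}\le C .
\end{equation}

\textit{Step 1: the breaches are small.}
Let
$$
\beta(t)=\big|\supp\nabla\Theta\cap\{f(t)<\la(m+\eps)\}\big| .
$$
Choose a non-negative $\phi_1\in C_c^\infty((m+\eps,m+2\eps))$ with integral $1$, and set
$$
I(t)=\la^{-1}\iint_{y>f}\Theta_1(x)\,\phi_1(y/\la)\,dz .
$$
Then $\beta\le I$, and $I(0)=0$ for large $n$. Apply \eqref{transport} on $\{y>f\}$, with \eqref{uh} for the horizontal term and the Cauchy--Schwarz inequality for the vertical one. This gives $|I'|\le C\la^{-1}+C\la^{-3/2}\|u\|$. By \eqref{basic}, we get $\beta(t)\le C\tau^{1/2}$ on $[0,T]$.

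\textit{Step 2: little light fluid escapes.}
Choose $\phi\in C_c^\infty((m-\tau,m+\tau);[0,1])$ with $\phi(m)=1$ and $|\phi'|\le2/\tau$. Let $\Phi(y)=\phi(y/\la)$. Testing with $-\Theta\Phi'$ on $\{y>f\}$ and using \eqref{uv}, we find
$$
\ddt\int\Theta\,\Phi(f)\,dx=-\iint_{y>f}\Phi'\,u^h\cdot\nabla\Theta\,dz+\iint_{y>f}\Theta\,\Phi''\,\partial_yp\,dz .
$$
Only points with $f(t,x)<\la(m+\eps)$ contribute to the first integral. By \eqref{uh}, it is bounded by $C\beta(t)/(\tau\la)$, so its time integral is at most $C\tau^{1/2}$. For fixed $\tau$, the time integral of the second term tends to $0$ by Lemma~\ref{L:pressure}. Since $\Theta\le1$, Proposition~\ref{P:fall} with $c=2$ yields
$$
\int\Theta\,\phi(g)\,dx\le\int\phi(g-2\tau)\,dx+C\tau^{1/2}.
$$
The result follows from the choice of $\phi$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:robust}}

Suppose that the conclusion fails. After extracting a subsequence, there is $\tau_1>0$ such that \eqref{H} holds for every $\tau\in(0,\tau_1]$. We may assume that $\tau_1\le\tau_0$, where $\tau_0$ is given by the proposition used below.

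If $d\ge2$, let $\tau\to0$ in Proposition~\ref{P:crater}. Since $\{g>m\}$ has finite measure, we get $|D\cap\{g=m\}|=0$, which contradicts \eqref{crater}.

If $d=1$, let $m$ be the minimum in \eqref{valley}, attained at a point $b$ where $g$ is differentiable. Choose $Y$ with $m<Y<\min\{g(x_1),g(x_2)\}$, and let $0<h<Y-m$. Apply Proposition~\ref{P:valley} and let $\phi$ decrease to $\un_{[m,m+h]}$. For all $\tau\in(0,\tau_1]$ we obtain
$$
\big|(x_1,x_2)\cap\{g\le m+h\}\big|\le\big|\{m+c\tau\le g\le m+c\tau+h\}\big| .
$$
Integrating in $\tau$ and using Fubini's theorem,
$$
\tau_1\,\big|(x_1,x_2)\cap\{g\le m+h\}\big|\le\frac hc\,\big|\{g\ge m\}\big| .
$$
But $g(b+r)-m=o(|r|)$, so the left-hand side divided by $h$ tends to $+\infty$ as $h\to0$. This is a contradiction.\qed

\section{Linearization about vertical walls}\label{S:morse}

In this section $d=1$ and $\nu_\pm=1$. We assume that $g$ and $m$ satisfy the hypotheses of Theorem~\ref{T:2d}~$ii)$, with $0<m<\sup g$.

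The level set $\{g=m\}$ is compact and its points are isolated, so it is finite. Let $b_1,\dots,b_N$ be its critical points, where $N\ge1$, and set
$$
\epsilon_j=\sign g''(b_j),\qquad c_j=\sqrt{2/|g''(b_j)|}.
$$
For a regular point $x_*$ of the level set, define
\begin{equation}\label{V}
W_{x_*}(y)=\sum_{j=1}^Nc_j\sign(b_j-x_*)\RE\big(\epsilon_jy+i|b_j-x_*|\big)^{-1/2},
\end{equation}
with the principal branch of the square root. Finally set
$$
\Gamma=\max_{x_*}\ \sup_{y\in\R}\big(-g'(x_*)\,W_{x_*}'(y)\big),
$$
where the maximum is taken over the regular points of $\{g=m\}$.

\begin{proposition}\label{P:morse}
We have $\Gamma>0$ and $\displaystyle\limsup_{\la\to+\infty}\la^{1/2}\,T(\la g)\le1/\Gamma$.
\end{proposition}

\subsection{The shear does not vanish}

Let $x_-<x_+$ be the infimum and the supremum of $\{g>m\}$. Neither is a strict local extremum of $g$, so both are regular points of the level set.

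For $r>0$, the function $\RE(\epsilon y+ir)^{-1/2}$ is the Poisson extension to height $r$ of $(\epsilon y)_+^{-1/2}$. Hence, at frequencies $k>0$, the Fourier transform of $W_{x_*}$ is
$$
\sqrt{\pi/k}\,\sum_jc_j\sign(b_j-x_*)\,e^{-i\epsilon_j\pi/4}\,e^{-k|b_j-x_*|}.
$$
Suppose that $W_{x_*}\equiv0$. Exponentials with distinct rates are linearly independent, so each distance $|b_j-x_*|$ must occur twice. Then $x_*$ is the arithmetic mean of the $b_j$. This cannot hold for both $x_-$ and $x_+$.

Thus $W_{x_*}\not\equiv0$ for some regular point $x_*$. Since $W_{x_*}$ tends to $0$ at $\pm\infty$, its derivative takes both signs. This proves that $\Gamma>0$.

\subsection{Proof of the bound on the lifespan}

Let $\theta>0$. Assume that, along a sequence $\la\to+\infty$, there are graph solutions with data $\la g$ on $[0,T]$, where $T=\theta\la^{-1/2}$. We must show that $\theta\Gamma\le1$.

Let $\mu_t$, $v$ and $w$ be given by Lemma~\ref{L:BS} with $\alpha=m/4$. We move the origin of the $y$-axis to the height $\la m$. The interface becomes $y=F(t,x)$ with $F=f-\la m$, and \eqref{BS} holds for $y\ge-\la m/2$. We write $\chi_t=\un_{\{y<F(t,x)\}}$.

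At $t=0$, as $\la\to+\infty$, we have $\chi_0\to\chi_\infty:=\un_{\{g(x)>m\}}$ almost everywhere. Moreover, against continuous compactly supported functions,
\begin{equation}\label{mu0}
\la^{1/2}\mu_0\rightharpoonup\mu_\infty:=\sum_jc_j\,\delta_{b_j}(dx)\otimes(\epsilon_jy)_+^{-1/2}\,dy .
\end{equation}
Indeed, substitute $x=b_j+\la^{-1/2}r$ near $b_j$, and note that the regular points contribute $O(\la^{-1})$ to $\mu_0$.

\textit{Step 1: a weighted bound.}
We claim that
\begin{equation}\label{Q}
Q(t):=\int\jb{y}^{-1}\,d\mu_t\le C\la^{-1/2}\quad\text{on }[0,T].
\end{equation}
This holds at $t=0$, because $|g(x)-m|\ge C^{-1}\operatorname{dist}(x,\{g=m\})^2$ on the bounded set $\{g>m/4\}$.

Let $\Phi(y)=\jb{y}^{-1}\vartheta(y/\la)$, where $\vartheta\in C_c^\infty((-m/2,m/2);[0,1])$ equals $1$ near $0$. Then
$$
\int\Phi\,d\mu_t\le Q(t)\le\int\Phi\,d\mu_t+C\la^{-1},\qquad |\Phi'|\le C\jb{y}^{-2},\qquad|\Phi''|\le C\jb{y}^{-3}.
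$$
By Lemma~\ref{L:level}~$i)$ and \eqref{BS},
$$
\ddt\int\Phi\,d\mu_t=-2\int\Phi'\,d\mu_t+\int\Phi''(y)\int_{\{F>y\}}v^v\,dx\,dy .
$$
For $y\in\supp\Phi$, the set $\{F>y\}$ has measure at most $C$. Also $\int_\R|K^v(x,y)|\,dx=1$ and $|K^v(x,y)|\le1/|y|$. Hence
$$
\int_{\{F>y\}}|v^v|\,dx\le C\int\jb{y-y'}^{-1}\,d\mu_t(x',y')+C\la^{-1/2}.
$$
Since $\int\jb{y}^{-3}\jb{y-y'}^{-1}dy\le C\jb{y'}^{-1}$, we conclude that
$$
\Big|\ddt\int\Phi\,d\mu_t\Big|\le CQ(t)+C\la^{-1/2}.
$$
As $T\le1$ for large $\la$, Gronwall's lemma gives \eqref{Q}.

\textit{Step 2: the configuration does not move at leading order.}
For any ball $B$ we have $\iint_B|K(z-z')|\,dz\le C_B\jb{y'}^{-1}$. So \eqref{BS} and \eqref{Q} give $\|v(t)\|_{L^1(B)}\le C_B\la^{-1/2}$.

Let $\varphi\in C_c^\infty(\R^2)$. For large $\la$, using $\partial_y\varphi$ as a test function in \eqref{transport}, we find
\begin{equation}\label{dmu}
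\ddt\int\varphi\,d\mu_t=D_\la(t):=-2\int\partial_y\varphi\,d\mu_t+\iint\chi_t\,v\cdot\nabla\partial_y\varphi\,dz .
\end{equation}
In particular $|D_\la|\le C\la^{-1/2}$. Likewise, the derivative of $\iint\chi_t\varphi\,dz$ is bounded. Since $T\to0$, it follows that for any choice of times $t_\la\in[0,T]$,
\begin{equation}\label{conv}
\la^{1/2}\mu_{t_\la}\rightharpoonup\mu_\infty,\qquad \chi_{t_\la}\to\chi_\infty\ \text{ in }L^1_{\rm loc}.
\end{equation}
The second convergence is strong because a weakly convergent sequence of indicator functions, whose limit is an indicator function, converges in $L^1_{\rm loc}$.

\textit{Step 3: the motion of a wall.}
Fix a regular point $x_*$ of $\{g=m\}$. Let $\varphi\ge0$ be supported in a vertical strip around $x_*$ whose base contains no other point of this level set. Set $v_\infty=K*\mu_\infty$. The integral converges on the strip, and $v_\infty$ is smooth and divergence-free there. By the formula for the Poisson extension recalled above, $v_\infty^h(x_*,y)=W_{x_*}(y)$. We claim that, for any times $t_\la\in[0,T]$ at which \eqref{BS} holds,
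\begin{equation}\label{limD}
\la^{1/2}D_\la(t_\la)\to\iint\chi_\infty\,v_\infty\cdot\nabla\partial_y\varphi\,dz .
\end{equation}

The first term in \eqref{dmu} contributes $-2\int\partial_y\varphi\,d\mu_\infty=0$. To treat the second one, let $\zeta_R$ be a continuous cutoff with values in $[0,1]$, equal to $1$ for $|z|\le R$ and to $0$ for $|z|\ge2R$. Write
$$
\la^{1/2}v=K*(\zeta_R\la^{1/2}\mu_{t_\la})+w_R .
$$
Since $K\in L^1_{\rm loc}$, \eqref{conv} implies that the first term converges in $L^1_{\rm loc}$ to $K*(\zeta_R\mu_\infty)$.

For $R$ large, \eqref{BS} and \eqref{Q} show that $|w_R|\le C$ and $|\nabla w_R|\le C(R^{-1}+\la^{-1})$ on a fixed ball containing $\supp\varphi$. So $w_R$ differs there from a bounded constant vector by $O(R^{-1}+\la^{-1})$. Constant vectors do not contribute in the limit, because
$$
\iint\chi_{t_\la}\nabla\partial_y\varphi\,dz\to\iint\chi_\infty\nabla\partial_y\varphi\,dz=0,
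$$
the function $\chi_\infty$ being independent of $y$. Letting $\la\to+\infty$ and then $R\to+\infty$ proves \eqref{limD}.

By the divergence theorem and an integration by parts in $y$, the limit in \eqref{limD} is equal to
$$
\sign\big(g'(x_*)\big)\int W_{x_*}'(y)\,\varphi(x_*,y)\,dy .
$$

\textit{Step 4: conclusion.}
The times $t_\la$ are arbitrary outside a null set, so the convergence \eqref{limD} is essentially uniform on $[0,T]$. The substitution $y=\la(g(x)-m)$ gives
$$
\la\int\varphi\,d\mu_0\to\frac1{|g'(x_*)|}\int\varphi(x_*,y)\,dy .
$$
We integrate \eqref{dmu} over $[0,\theta\la^{-1/2}]$ and use that $\mu_T$ is a positive measure:
$$
0\le\lim_{\la\to+\infty}\la\int\varphi\,d\mu_T=\frac1{|g'(x_*)|}\int\varphi(x_*,y)\big(1+\theta\,g'(x_*)W_{x_*}'(y)\big)\,dy .
$$
As $\varphi\ge0$ is arbitrary, we get $1+\theta g'(x_*)W_{x_*}'(y)\ge0$ for all $y$ and all regular points $x_*$. This means that $\theta\Gamma\le1$, and Proposition~\ref{P:morse} is proved.\qed

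\section{Proof of the main theorems}\label{S:end}

\subsection{Valleys in the endpoint space}

\begin{lemma}\label{L:flat}
If $g\in H^{3/2}(\R)$ has a local minimum at $b$, then $g$ is differentiable at $b$.
\end{lemma}

\begin{proof}
By the Fourier inversion formula and the Cauchy--Schwarz inequality,
$$
|g(b+r)+g(b-r)-2g(b)|\le C\int\min\{1,r^2\xi^2\}\,|\hat g(\xi)|\,d\xi\le C|r|\,\|g\|_{H^{3/2}} .
$$
For smooth functions the left-hand side is $O(r^2)$. By density, it is $o(|r|)$ for every $g\in H^{3/2}$. For small $r$, both $g(b+r)-g(b)$ and $g(b-r)-g(b)$ are non-negative, so each of them is $o(|r|)$.
\end{proof}

\subsection{End of the proof}

\textit{Proof of Theorem~\ref{T:2d}.}
The reflection $y\mapsto-y$ transforms a graph solution with datum $f_0$ into a graph solution with datum $-f_0$, with $\nu_+$ and $\nu_-$ exchanged. So we may assume in $i)$ that $g$ has a valley, and in $ii)$ that $m>0$. Statement $i)$ follows from Lemma~\ref{L:flat} and Theorem~\ref{T:robust} with $g_n=g$. Statement $ii)$ follows from Proposition~\ref{P:morse}.

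\medskip
\textit{Proof of Theorem~\ref{T:generic}.}
Fix $g_*\in C_c^\infty(\R^d)$ having a flat valley if $d=1$, or a crater if $d\ge2$. Let $\mathcal D$ be the set of functions $g_0+\eps g_*(\cdot-a)$, where $g_0\in C_c^\infty(\R^d)$, $\eps>0$, and $a$ is such that the two terms have disjoint supports. This set is dense in $H^s(\R^d)$, and Theorem~\ref{T:robust} applies to each of its elements.

Since $H^s$ embeds continuously in $E$, each $g\in\mathcal D$ has an open neighborhood $\mathcal N_g$ in $H^s$ and a threshold $\la_g$ such that
$$
T(\la\tilde g)\le\la\qquad\text{for all }\tilde g\in\mathcal N_g\text{ and }\la\ge\la_g .
$$
Otherwise we could find sequences contradicting Theorem~\ref{T:robust}. The set $\mathcal O=\bigcup_{g\in\mathcal D}\mathcal N_g$ has the required properties.

\medskip
\textit{Proof of Corollary~\ref{C:endpoint}.}
Condition \eqref{valley} is open for the uniform norm, hence in $H^{3/2}(\R)$, and it holds on the dense set $\mathcal D$. By~\cite[Theorem~1.1]{AN}, each datum in $H^{3/2}(\R)$ gives rise to a local solution which is continuous with values in $H^{3/2}(\R)$, and this solution is global if the $\dot H^{3/2}$-norm of the datum is small. By Proposition~\ref{P:endpoint}, its lifespan is at most $T(\la g)$. This is finite for large $\la$ by Theorem~\ref{T:2d}~$i)$.\qed

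\begin{thebibliography}{99}

\bibitem{AK} T.~Alazard and H.~Koch, \emph{The Hele-Shaw semi-flow}, preprint, 2023.

\bibitem{AL} T.~Alazard and O.~Lazar, \emph{Paralinearization of the Muskat equation and application to the Cauchy problem}, Arch. Ration. Mech. Anal. 237 (2020).

\bibitem{AN} T.~Alazard and Q.-H.~Nguyen, \emph{Endpoint Sobolev theory for the Muskat equation}, Comm. Math. Phys. 397 (2023).

\bibitem{Cameron} S.~Cameron, \emph{Global well-posedness for the two-dimensional Muskat problem with slope less than 1}, Anal. PDE 12 (2019).

\bibitem{CCFG} \'A.~Castro, D.~C\'ordoba, C.~Fefferman and F.~Gancedo, \emph{Breakdown of smoothness for the Muskat problem}, Arch. Ration. Mech. Anal. 208 (2013).

\bibitem{CCFGL} \'A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo and M.~L\'opez-Fern\'andez, \emph{Rayleigh--Taylor breakdown for the Muskat problem with applications to water waves}, Ann. of Math. 175 (2012).

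\bibitem{CNX} K.~Chen, Q.-H.~Nguyen and Y.~Xu, \emph{The Muskat problem with $C^1$ data}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem{CCGS} P.~Constantin, D.~C\'ordoba, F.~Gancedo and R.~M.~Strain, \emph{On the global existence for the Muskat problem}, J. Eur. Math. Soc. 15 (2013).

\bibitem{CGSV} P.~Constantin, F.~Gancedo, R.~Shvydkoy and V.~Vicol, \emph{Global regularity for 2D Muskat equations with finite slope}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017).

\bibitem{CG} D.~C\'ordoba and F.~Gancedo, \emph{Contour dynamics of incompressible 3-D fluids in a porous medium with different densities}, Comm. Math. Phys. 273 (2007).

\bibitem{CGZ} D.~C\'ordoba, J.~G\'omez-Serrano and A.~Zlato\v{s}, \emph{A note on stability shifting for the Muskat problem, II: From stable to unstable and back to stable}, Anal. PDE 10 (2017).

\bibitem{CL} D.~C\'ordoba and O.~Lazar, \emph{Global well-posedness for the 2D stable Muskat problem in $H^{3/2}$}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

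\bibitem{Dai} M.~Dai, \emph{Finite-time blowup for 2D unforced IPM}, arXiv:2610.06712.

\bibitem{DLL} F.~Deng, Z.~Lei and F.~Lin, \emph{On the two-dimensional Muskat problem with monotone large initial data}, Comm. Pure Appl. Math. 70 (2017).

\bibitem{DGN} H.~Dong, F.~Gancedo and H.~Q.~Nguyen, \emph{Global well-posedness for the one-phase Muskat problem}, Comm. Pure Appl. Math. 76 (2023).

\bibitem{GGPS} F.~Gancedo, E.~Garc\'ia-Ju\'arez, N.~Patel and R.~M.~Strain, \emph{On the Muskat problem with viscosity jump: global in time results}, Adv. Math. 345 (2019).

\bibitem{KY} A.~Kiselev and Y.~Yao, \emph{Small scale formations in the incompressible porous media equation}, Arch. Ration. Mech. Anal. 247 (2023).

\bibitem{Otto} F.~Otto, \emph{Evolution of microstructure in unstable porous media flow: a relaxational approach}, Comm. Pure Appl. Math. 52 (1999).

\bibitem{Yortsos} Y.~C.~Yortsos, \emph{A theoretical analysis of vertical flow equilibrium}, Transp. Porous Media 18 (1995).

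\bibitem{Zheng} F.~Zheng, \emph{Finite-time blowup of the IPM equation from smooth initial data without forcing}, arXiv:2610.06544.

\bibitem{Zlatos} A.~Zlato\v{s}, \emph{The 2D Muskat problem II: Stable regime small data singularity on the half-plane}, preprint, 2024.

\bibitem{Besov} \emph{Well-posedness of the gravity-driven Muskat problem in the critical Besov space $B^{1+1/p}_{p,1}(\R)$}, arXiv:2612.15014.

\end{thebibliography}

\end{document}
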